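\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\KL}{KL}

\begin{document}
\title{Dimension of harmonic measure on self-affine carpets and sponges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the dimension drop problem for harmonic measure on Lalley--Gatzouras sponges and on Bara\'nski sponges with distinguishable coordinates, in every ambient dimension $d\geq2$. Harmonic measure on a nonpolar sponge $K$ has smaller Hausdorff dimension than $K$ except in exactly two cases: $K$ is a $(d-1)$-dimensional graph of an explicit kind, or $\dim K=d-2$. The second case occurs, already for an affine Cantor repeller in $\R^3$. In all other cases there is $\delta>0$ such that the harmonic measure of every domain, restricted to $K$, has dimension at most $\dim K-\delta$. When $K$ is the unit cube, this is Bourgain's theorem.
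\end{abstract}
\maketitle

\section{Introduction}

Let $K\subset\R^d$ be a compact set generated by an expanding map or by an iterated function system, and let $\omega$ be the hitting distribution of Brownian motion on $K$. Is $\omega$ carried by a set of smaller Hausdorff dimension than $K$? If it is not, what does this say about $K$? Can the loss of dimension be bounded below when parts of $K$ are removed, or other obstacles are added? The inequality $\dim\omega<\dim K$ is called \emph{dimension drop}.

The first examples were the self-similar Cantor sets of Carleson \cite{Ca} and of Makarov and Volberg \cite{MV}. Volberg \cite{Vo}, Zdunik \cite{Zd}, and Urba\'nski and Zdunik \cite{UZ} proved dimension drop for large classes of conformal repellers. Batakis \cite{Bat} and Batakis and Zdunik \cite{BZ} treated constructions in which the similarities vary from step to step. The search for general criteria has concentrated on Ahlfors regular sets. There, Azzam \cite{Az}, Tolsa \cite{To}, and Cai and Tolsa \cite{CT} proved dimension drop in various ranges of dimension, while David, Jeznach and Julia \cite{DJJ} and Cai, Jeznach and Tolsa \cite{CJT} found sets of fractional dimension for which it fails.

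There are also bounds valid for all domains. Jones and Wolff \cite{JW} proved $\dim\omega\leq1$ in the plane, and Bourgain \cite{Bo} proved $\dim\omega\leq d-\delta(d)$ in $\R^d$. The latter bound was recently lowered to $d-1+e^{-2}$ by Colbrook and Sadeghi, and slightly further by Badger and Jain; see \cite{BJ} for both results. It cannot be lowered to $d-1$ \cite{Wo}.

We consider the nonconformal case. Its basic examples are the carpets of Bedford \cite{Be} and McMullen \cite{Mc}. Given integers $2\leq m<n$, one keeps some rectangles of the $m\times n$ grid in the unit square and iterates. If $t_i$ rectangles are kept in the $i$th column, the limit set has Hausdorff dimension
\begin{equation}\label{McM}
\log_m\sum_i t_i^{\log_n m}.
\end{equation}
Lalley and Gatzouras \cite{LG} and Bara\'nski \cite{Bar} allowed rectangles of different sizes. The analogues in $\R^d$, called sponges, were studied by Kenyon and Peres \cite{KP} and by Das and Simmons \cite{DS}.

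The earlier methods meet three obstacles here. The dynamics does not preserve harmonic functions, so there is no reason for $\omega$ to be a Gibbs measure. The sets are usually not Ahlfors regular. Finally, when $d\geq3$ there may be no invariant measure of full dimension with which to compare $\omega$ \cite{DS}. To our knowledge, outside the cases covered by the results above, the problem has been open even for Bedford--McMullen carpets.

We answer all three questions for the sponges of Definition \ref{sponge}. Theorem \ref{thm1} says that if $\dim K>d-2$ and $K$ is not \emph{flat} (Definition \ref{flat}), then there is $\delta>0$ such that
$$\dim(\omega|_K)\leq\dim K-\delta$$
for the harmonic measure $\omega$ of \emph{every} domain. Theorem \ref{thm2} shows that both hypotheses are necessary, and so gives a complete classification.

The proof of Theorem \ref{thm1} has two parts. The dimension of a sponge is governed by a weighted sum of the entropies of its coordinate factors. We use this functional, in the form given in \cite{DS}, to show that a harmonic measure of nearly full dimension is close in relative entropy to a measure with independent digits. At small scales such a measure looks like a product of measures on the coordinate axes. We then show that such a product cannot be the Laplacian of a nonnegative function which vanishes on a part of it of positive mass, unless it lies in a hyperplane and its other factors are not singular.

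Several ideas come from earlier work. Comparing $\omega$ with a measure of full dimension, and then continuing an identity for the Green function analytically, is the strategy of the conformal theory \cite{MV,Vo,Zd}. The product structure of magnified carpets appears in \cite{BK,FFS}. Averaging entropy over scales is the method of \cite{HS}. Blow-ups of Green functions of arbitrary domains, taken as subharmonic functions at typical points and scales, are used in \cite{BJ}.

Section \ref{bg} contains definitions and known results. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{main1} and \ref{main2}. Section \ref{ex} gives examples, among them a carpet which has dimension drop in $\R^2$ but not in $\R^3$. Section \ref{pr} lists some questions.

\section{Background}\label{bg}

Throughout, $d\geq2$, balls are open, and $\dim$ is Hausdorff dimension. The dimension of a measure is the least dimension of a Borel set that carries it. Lebesgue measure is written $|\cdot|$, and $\KL$ is relative entropy.

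By a \emph{harmonic measure} we mean the harmonic measure $\omega$, on the finite boundary, of a Greenian domain $\Omega\subset\R^d$ with a pole $o\in\Omega$. Its null sets do not depend on $o$. We use the following standard facts; see \cite{AG} and \cite[Theorem 4.1.9]{Ho}.

\begin{enumerate}
\item[(P1)] The suitably normalized Green function extends to a subharmonic function $G\geq0$ on $\R^d\setminus\{o\}$, with $\Delta G=\omega$ there. It vanishes on $\partial\Omega$ outside a polar set, and $\omega$ gives polar sets measure zero.
\item[(P2)] The value of a subharmonic function $u$ at $z$ is the limit of its means over $B(z,r)$ as $r\to0$. If $u(z)=0$ and $\lambda=\Delta u$, the mean of $u$ over $\partial B(z,r)$ is
$$c_d\int_0^r\lambda(B(z,t))\,t^{1-d}\,dt.$$
If $u\geq0$, its supremum on $B(z,r/2)$ is at most $2^d$ times its mean over $B(z,r)$.
\item[(P3)] A uniformly bounded sequence of subharmonic functions has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function.
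\item[(P4)] For $d\geq3$, Borel sets of dimension less than $d-2$ are polar. A compact set which carries a nonzero measure with bounded Newtonian potential is not polar.
\end{enumerate}

\begin{theorem}\cite{Da}\label{Dahlberg}
On the boundary of a bounded Lipschitz domain in $\R^d$, harmonic measure and $\mathcal H^{d-1}$ are mutually absolutely continuous.
\end{theorem}

\begin{theorem}\cite{Pe}\label{Peres}
Let $K$ be a Bedford--McMullen carpet of dimension $s$ whose nonzero column counts $t_i$ are not all equal. For small $c>0$, the set $K$ has infinite Hausdorff measure in the gauge $r^s\exp(-c|\log r|/(\log|\log r|)^2)$.
\end{theorem}

We also need an averaged doubling property, which every measure has.

\begin{lemma}\label{jumps}
Let $\omega$ be a finite measure on $\R^d$, and put $\Lambda_n(y)=-\log\omega(B(y,e^{-n}))$. There is $C_d$, depending only on $d$, such that for $\omega$-a.e.\ $y$,
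$$\limsup_{n\to\infty}\frac1n\sum_{i=0}^{n-1}(\Lambda_{i+1}(y)-\Lambda_i(y))^2<C_d.$$
\end{lemma}

\begin{proof}
Fix a translate of the dyadic grid. Let $E_k(y)$ be its cube of side $2^{-k}$ containing $y$, and put $J_k(y)=\log(\omega(E_k(y))/\omega(E_{k+1}(y)))$. A cube has $2^d$ children, so the conditional second and fourth moments of $J_k$ given $E_k$ are bounded in terms of $d$. By the strong law for martingale differences, $\limsup n^{-1}\sum_{k<n}J_k^2$ is a.e.\ bounded in terms of $d$.

Now use the $2^d$ translates by vectors in $\{0,1/3\}^d$. A ball of diameter less than $2^{-k}/3$, with $k\geq0$, lies in a cube of side $2^{-k}$ of one of these grids. A cube of diameter less than $e^{-i-1}$ containing $y$ lies in $B(y,e^{-i-1})$. Hence, for large $i$, the nonnegative number $\Lambda_{i+1}-\Lambda_i$ is at most the sum of the $J_k$ over all these grids and over $|k-i/\log2|\leq C(d)$. The lemma follows.
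\end{proof}

We now define the sponges. A \emph{contraction} is a map $f(t)=rt+c$ of $[0,1]$ into itself, with ratio $0<r<1$. Two contractions are \emph{disjoint} if their images of $(0,1)$ are disjoint. Let $D$ be a finite nonempty set of $d$-tuples $a=(a_1,\dots,a_d)$ of contractions, called \emph{letters}. Each letter acts coordinatewise on $[0,1]^d$. Write the ratio of $a_j$ as $e^{-\chi_j(a)}$, and let $\chi_-$ and $\chi_+$ be the least and greatest of the numbers $\chi_j(a)$. Let $\Sigma=D^{\N}$, with shift $\sigma$, and put
$$\pi(x)=\lim_{k\to\infty}x_1\circ\dots\circ x_k(0),\qquad K=\pi(\Sigma).$$
The $j$th component of the letter $x_i$ is written $x_{i,j}$.

\begin{definition}\label{sponge}
We call $K$ a \emph{sponge} if one of the following conditions holds.
\begin{enumerate}
\item[(LG)] For every $a\in D$, $\chi_1(a)<\dots<\chi_d(a)$. If $a\neq b$ and $j$ is the least index with $a_j\neq b_j$, then $a_j$ and $b_j$ are disjoint.
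\item[(B)] Whenever $a_j\neq b_j$, they are disjoint. The functions $\chi_1,\dots,\chi_d$ on $D$ are pairwise different.
\end{enumerate}
\end{definition}

These are the Lalley--Gatzouras sponges and the Bara\'nski sponges with distinguishable coordinates. The boxes $a([0,1]^d)$ may touch. If both conditions hold, we fix either one.

An order $\prec$ on $\{1,\dots,d\}$ is \emph{admissible} if it is the usual order in case (LG), or any total order in case (B). Given such an order, the \emph{fibres} of the coordinate $j$ are the sets
$$A_j(a)=\{b_j: b\in D,\ b_l=a_l\text{ for all }l\prec j\},\qquad a\in D.$$
The members of a fibre are pairwise disjoint. The coordinate $j$ is \emph{trivial} if each of its fibres has one member. It is \emph{full} if, for each of its fibres, the images of $[0,1]$ cover $[0,1]$.

\begin{definition}\label{flat}
A sponge $K$ is \emph{flat} if $\dim K=d-1$ and, for some admissible order, one coordinate is trivial and all the others are full.
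\end{definition}

\section{Main Result-Part 1}\label{main1}

\noindent\textbf{Setting.} $K\subset\R^d$ is a sponge and $s=\dim K$.

\medskip
\noindent\textbf{Convention.} In no coordinate $j$ do the maps $a_j$ all fix $0$, or all fix $1$. If they do, we replace each $a_j$ by the contraction of the same ratio which fixes $1/2$. This translates $K$ and affects neither Definition \ref{sponge} nor flatness. Consequently, if a finite word contains every letter, the corresponding composition maps $[0,1]^d$ into $(0,1)^d$.

\begin{theorem}\label{thm1}
Suppose that $s>d-2$ and that $K$ is not flat. Then there is $\delta>0$ such that every harmonic measure $\omega$ in $\R^d$ satisfies $\dim(\omega|_K)\leq s-\delta$.
\end{theorem}

\begin{remark}
Nothing is assumed about the domain or about its position relative to $K$. The proof uses compactness and gives no value for $\delta$.
\end{remark}

\subsection{A rigidity property of product measures}

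Let $A_1,A_2,\dots$ be families of pairwise disjoint contractions, all taken from one finite set. Let $w_i$ be a strictly positive probability vector on $A_i$, and let $\ell>0$. Choose $f_i\in A_i$ independently with laws $w_i$. We call the law of $\ell\lim_i f_1\circ\dots\circ f_i(0)$ a \emph{Moran measure}, and we call the intervals $\ell f_1\circ\dots\circ f_i([0,1])$ its \emph{intervals of level $i$}.

The measure is \emph{repetitive} if there is a pair $(A,w)$, with $\#A\geq2$, such that
\begin{equation}\label{rep}
(A_{i+1},w_{i+1})=(A_{i+2},w_{i+2})=(A,w)
\end{equation}
for infinitely many $i$. A repetitive Moran measure has no atoms.

\begin{proposition}\label{rigid}
Let $\lambda=\lambda_1\times\dots\times\lambda_d$, where at most one factor is a point mass and the others are repetitive Moran measures. Let $u\geq0$ be a bounded subharmonic function on an open set, with $\Delta u=\lambda$ there. Suppose that $\lambda\{u=0\}>0$. Then one factor is a point mass, and none of the others is singular with respect to Lebesgue measure.
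\end{proposition}

\begin{proof}
Restrict $u$ to a small open box $U=U_1\times\dots\times U_d$ such that $Z=\{u=0\}\cap U$ has positive $\lambda$-measure. If one factor is a point mass, then $\lambda$ lives on a hyperplane. In that case we take $U$ symmetric about the hyperplane and replace $u$ by its even part. This changes neither $\Delta u$ nor the values of $u$ on the hyperplane.

Fix $j$ such that $\lambda_j$ is repetitive. Write points as $(\xi,\xi')\in U_j\times U'$, and write $\lambda=\lambda_j\times\lambda'$. Fix distinct $f,g\in A$.

\smallskip
\emph{Step 1: local symmetries of $\lambda$.} Call $J=\phi([0,1])$, where $\phi=\ell f_1\circ\dots\circ f_i$, \emph{special} if $J\subset U_j$ and \eqref{rep} holds for $i$. The maps $\phi\circ f\circ g$ and $\phi\circ g\circ f$ have the same slope. Their images of $[0,1]$ are therefore intervals $I$ and $I+\gamma$ in $J$, and these have disjoint interiors, so $\gamma\neq0$. Translation by $\gamma$ carries $\lambda_j|_I$ to $\lambda_j|_{I+\gamma}$, and $\lambda_j(I)=w(f)w(g)\lambda_j(J)$. Call $J$ \emph{marked} if
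\begin{equation}\label{marked}
\lambda\big(Z\cap(Z-\gamma e_j)\cap(I\times U')\big)>0.
\end{equation}

There are countably many special intervals. By Fubini's theorem, for $\lambda'$-a.e.\ $\xi'$ the section $Z_{\xi'}$ has relative $\lambda_j$-measure at most $1-w(f)w(g)$ in every unmarked special interval. By martingale convergence, its relative measure in the interval of level $i$ containing $\xi$ tends to $1$ for $\lambda_j$-a.e.\ $\xi\in Z_{\xi'}$. Hence, for $\lambda$-a.e.\ $(\xi,\xi')\in Z$, the point $\xi$ lies in arbitrarily short marked intervals.

\smallskip
\emph{Step 2: local symmetries of $u$.} Let $J$ be marked. On the box $\Int I\times U'$, the function $H=u(\cdot+\gamma e_j)-u$ has distributional Laplacian zero. It is everywhere the limit of its means over balls, so it is harmonic by Weyl's lemma. By \eqref{marked}, it vanishes on a set of positive $\lambda$-measure.

The zero set of a nonzero real analytic function on a box is null for any product of nonatomic probability measures. This follows by induction on the number of variables: if $H(\xi_0,\cdot)\not\equiv0$, then for almost every $\xi'$ the function $H(\cdot,\xi')$ is nonzero at $\xi_0$, and so has countably many zeros.

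Thus $H\equiv0$ if no factor is a point mass. If one factor is a point mass, the same fact shows that $H$ vanishes on the hyperplane. Then $H$ is odd by the reflection principle. It is also even, so again $H\equiv0$.

\smallskip
\emph{Step 3: absolute continuity.} Choose $\psi\in C_c^\infty(U')$ with $\int\psi\,d\lambda'=1$, and put
$$v(\xi)=\int u(\xi,\xi')\psi(\xi')\,d\xi',\qquad v_1(\xi)=\int u(\xi,\xi')\Delta\psi(\xi')\,d\xi'.$$
The function $v_1$ is bounded, and $v''=\lambda_j-v_1$ as distributions on $U_j$. Since $\lambda_j$ has no atoms, we may change $v$ on a null set so that it is $C^1$.

If $J$ is marked, Step 2 gives $v(\xi+\gamma)=v(\xi)$ on $I$. By Rolle's theorem $J$ meets the relatively closed set $Y_j=\{v'=0\}$. By Step 1, $\xi\in Y_j$ for $\lambda$-a.e.\ $(\xi,\xi')\in Z$, and in particular $\lambda_j(Y_j)>0$. For $\xi_1<\xi_2$ in $Y_j$,
$$\lambda_j([\xi_1,\xi_2])=\int_{\xi_1}^{\xi_2}v_1\leq\|v_1\|_\infty(\xi_2-\xi_1).$$
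So $\lambda_j|_{Y_j}$ is absolutely continuous, and $\lambda_j$ is not singular.

\smallskip
\emph{Step 4: there is a point mass.} Otherwise Step 3 applies to every $j$, and $\lambda|_Z$ is absolutely continuous in $\R^d$. This is impossible by \cite{APR}; here is a direct argument. Choose a Lebesgue density point $z\in Z$ at which $r^{-d}\lambda(B(z,r))$ has a finite positive limit. By (P2), for small $r$ the mean of $u$ over $B(z,r)$ is at least $cr^2$, and its supremum there is at most $Cr^2$. Hence $|B(z,r)\setminus Z|\geq(c/C)|B(z,r)|$, contrary to the choice of $z$.
\end{proof}

\subsection{Approximate cubes and weighted entropy}

For $x\in\Sigma$ and $n\geq0$, let $k_j(n,x)$ be the least $k\geq0$ with $\sum_{i\leq k}\chi_j(x_i)\geq n$. Then $n/\chi_+\leq k_j(n,x)\leq n/\chi_-+1$. The \emph{approximate cubes}
$$Q_n(x)=\{y\in\Sigma: y_{i,j}=x_{i,j}\text{ for all }j\text{ and all }i\leq k_j(n,x)\}$$
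form a finite partition $\cQ_n$ of $\Sigma$, and $\cQ_{n+1}$ refines $\cQ_n$. The image of $Q=Q_n(x)$ under $\pi$ lies in the box
$$R(Q)=\prod_{j=1}^d x_{1,j}\circ\dots\circ x_{k_j(n,x),j}([0,1]),$$
whose sides have lengths between $e^{-n-\chi_+}$ and $e^{-n}$.

Different cubes of $\cQ_n$ have boxes with disjoint interiors. Indeed, take the least $j$ for which their defining words differ. Neither word is a prefix of the other, and the maps at the first position of disagreement are disjoint. In case (LG) this uses $k_1\geq\dots\geq k_d$. It follows that a ball of radius $e^{-n}$ meets boundedly many of these boxes.

For a probability vector $q$ on $D$ and $I\subset\{1,\dots,d\}$, put
$$q_I(a)=q\{b: b_j=a_j\text{ for all }j\in I\},\qquad H_I(q)=-\sum_aq(a)\log q_I(a).$$
The function $H_I$ is concave, $0\leq H_I\leq\log\#D$, and $H_\emptyset=0$. We extend $\chi_j$ linearly to $\R^D$.

A \emph{path} is a Lipschitz map $F:[0,\infty)\to\R^D$ with $F(0)=0$ whose derivative is a.e.\ a probability vector. The space $\cF$ of paths is compact and metrizable under locally uniform convergence. For $\alpha>0$ put $F^\alpha(t)=F(\alpha t)/\alpha$. The \emph{empirical path} $F_{x,N}$ of $x\in\Sigma$ has derivative $\delta_{x_i}$ on $((i-1)/N,i/N)$.

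Define $\tau_j(F)\in[1/\chi_+,1/\chi_-]$ by $\chi_j(F(\tau_j))=1$, and let $I_F(t)=\{j:t<\tau_j(F)\}$. The \emph{weighted entropy} of $F$ is
$$S(F)=\int_0^\infty H_{I_F(t)}(F'(t))\,dt.$$
A \emph{profile} is a step function $p$ on $[0,\infty)$, with finitely many steps, whose values are strictly positive probability vectors on $D$. Put
$$S(F,p)=-\int_0^\infty\sum_aF_a'(t)\log p(t)_{I_F(t)}(a)\,dt,\qquad\mu_{p,N}=\prod_{i\geq1}p(i/N).$$
We have $k_j(N,x)=\lceil N\tau_j(F_{x,N})\rceil$. So, for fixed $p$ and uniformly in $x$,
\begin{equation}\label{mass}
-\log\mu_{p,N}(Q_N(x))=N\,S(F_{x,N},p)+O(1).
\end{equation}

The functional $S$ is that of Das and Simmons \cite{DS}, and the next lemma is a version of their dimension estimates.

\begin{lemma}\label{S}
(a) For each profile $p$, the function $S(\cdot,p)$ is continuous. Given $F\in\cF$ and $\eps>0$, there is a profile $p$ with
$$S(F,p)<S(F)+\eps,\qquad\int_0^{1/\chi_-}\|p-F'\|_1\,dt<\eps.$$
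The function $S$ is upper semicontinuous.

(b) For every $F\in\cF$, $\liminf_{n\to\infty}S(F^n)\leq s$.
\end{lemma}

\begin{proof}
(a) The $\tau_j$ are continuous on $\cF$, and convergence in $\cF$ implies weak-$*$ convergence of the derivatives. So $S(\cdot,p)$ is continuous.

Take a fine partition of $[0,1/\chi_-]$ which includes the points $\tau_j(F)$. Replace $F'$ by its average on each piece, and mix the result with a small multiple of the uniform vector. The averages tend to $F'$ in $L^1$ as the mesh tends to zero, so this gives the required $p$. Gibbs' inequality gives $S\leq S(\cdot,p)$ for every $p$. Hence $S=\inf_pS(\cdot,p)$ is upper semicontinuous.

(b) Let $q_i=F(i)-F(i-1)$ and $\mu=\prod_iq_i$. By the strong law for independent variables with bounded variances, for $\mu$-a.e.\ $x$ and all $j$ and $I$,
$$\sum_{i\leq k}\chi_j(x_i)=\chi_j(F(k))+o(k),\qquad-\sum_{i\leq k}\log(q_i)_I(x_i)=\sum_{i\leq k}H_I(q_i)+o(k).$$
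The first relation gives $k_j(n,x)=n\tau_j(F^n)+o(n)$. By concavity, $H_I(q_i)\geq\int_{i-1}^iH_I(F')$. Applying the second relation between consecutive values of the $k_j$, we get
$$-\log\mu(Q_n(x))\geq nS(F^n)-o(n).$$
Restrict $\mu$ to a set of positive measure on which this holds uniformly. A ball of radius $e^{-n}$ meets boundedly many boxes of level $n$, so the mass distribution principle gives (b).
\end{proof}

An optimal path need not be linear. The next lemma shows that it must nevertheless use all the letters most of the time.

\begin{lemma}\label{nondeg}
For each $\eta>0$ there are $\theta,T_0>0$ with the following property. If $S(F^\alpha)\geq s$ for all $\alpha>0$, then for some $T\in[T_0,1/\chi_+]$,
\begin{equation}\label{deg}
|\{t\leq T:\min_aF_a'(t)\leq2\theta\}|\leq\eta T.
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar q$ be the uniform vector, let $0<\theta<1/3$, and put $\tilde F(t)=(1-\theta)F(t)+\theta t\bar q$. This operation commutes with $F\mapsto F^\alpha$. We have $|\tau_j(\tilde F)-\tau_j(F)|\leq C\theta$ and $H_I(\tilde F')\geq(1-\theta)H_I(F')$.

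For $t<1/\chi_+$ the integrand in $S$ is the ordinary entropy $H$. If $q$ has an entry at most $2\theta$, then $\tilde q=(1-\theta)q+\theta\bar q$ has an entry at most $3\theta$, and
$$H(\tilde q)=-(1-\theta)\sum q\log\tilde q-\theta\sum\bar q\log\tilde q\geq(1-\theta)H(q)+\frac{\theta}{\#D}\log\frac1{3\theta}.$$
Therefore, with $C$ depending only on $D$,
$$S(\tilde F)\geq S(F)-C\theta+\frac{\theta}{\#D}\log\frac1{3\theta}\cdot|\{t\leq1/\chi_+:\min_aF_a'(t)\leq2\theta\}|.$$
Fix $\theta$ with $\eta\log(1/(3\theta))\geq(C+1)\chi_+\#D$.

Suppose that no $T_0$ works. Taking $T_0=1/(m^2\chi_+)$, we get paths $F_m$ with $S(\tilde F_m^\alpha)\geq s+\theta$ for $m^{-2}\leq\alpha\leq1$. Let $F$ be a limit point of $\tilde F_m^{1/m}$. By upper semicontinuity, $S(F^\alpha)\geq s+\theta$ for all $\alpha>0$. This contradicts Lemma \ref{S}(b).
\end{proof}

\subsection{Proof of Theorem \ref{thm1}: comparison with independent digits}

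Assume that $s>d-2$ and that no $\delta$ exists. We will show that $K$ is flat.

Let $\eps>0$ be small. There is a harmonic measure $\omega$ with $\dim(\omega|_K)>s-\eps/2$. The set where $\liminf\Lambda_n/n\leq s-\eps/2$ has dimension at most $s-\eps/2$, so it does not carry $\omega|_K$. By (P1) and Lemma \ref{jumps}, there are a compact set $E\subset K\cap\operatorname{supp}\omega$ with $\omega(E)>0$ and an integer $n_0$ such that, for $y\in E$ and $n\geq n_0$,
\begin{equation}\label{E}
G(y)=0,\qquad\Lambda_n(y)\geq(s-\eps)n,\qquad\sum_{i=0}^{n-1}(\Lambda_{i+1}(y)-\Lambda_i(y))^2\leq C_dn.
\end{equation}
Note that $\Lambda_0$ is bounded on $E$. Choose a probability measure $\nu$ on $\Sigma$ with $\pi\nu=\omega|_E/\omega(E)$.

We call a triple $(\omega,E,\nu)$ as above, satisfying \eqref{E}, an \emph{$\eps$-example}. It is also an $\eps'$-example for every $\eps'>\eps$. By \eqref{E}, with $C$ depending on the example,
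\begin{equation}\label{nu}
\nu(Q)\leq Ce^{-(s-\eps)N}\qquad(Q\in\cQ_N).
\end{equation}

Let $\cL$ be the set of paths $F$ such that, for every neighbourhood $V$ of $F$ and every $\eps>0$, some $\eps$-example satisfies
\begin{equation}\label{L}
\limsup_{N\to\infty}\nu\{x:F_{x,N}\in V\}>0.
\end{equation}

\begin{lemma}\label{limit}
The set $\cL$ is nonempty, it is invariant under $F\mapsto F^\alpha$ for all $\alpha>0$, and $\inf_{\cL}S=s$.
\end{lemma}

\begin{proof}
If $\cL$ were empty, compactness would give a finite open cover of $\cF$ and a single $\eps$ such that \eqref{L} fails for every member of the cover and every $\eps$-example. This is impossible, since $\nu(\Sigma)=1$. Invariance holds because the distance in $\cF$ between $F_{x,N}^\alpha$ and $F_{x,\lfloor\alpha N\rfloor}$ tends to zero uniformly in $x$.

Let $F\in\cL$ and $\eps>0$. By Lemma \ref{S}(a), there are $p$ and a neighbourhood $V$ of $F$ with $S(\cdot,p)<S(F)+\eps$ on $V$. By \eqref{mass}, at most $Ce^{(S(F)+\eps)N}$ cubes of $\cQ_N$ meet $\{x:F_{x,N}\in V\}$. Now \eqref{nu} and \eqref{L} give $S(F)\geq s-2\eps$. So $S\geq s$ on $\cL$. Invariance and Lemma \ref{S}(b) give $\inf_{\cL}S\leq s$.
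\end{proof}

We now fix constants which depend only on the sponge.
\begin{itemize}
\item Choose $\beta\in(d-2,s)$, with $\beta>d-1$ if $s>d-1$. Put $\kappa=(s-\beta)^2/(4C_d)$.
\item Choose $0<\eta<1/2$ with $6d(\chi_++1)\eta/\chi_-\leq\kappa/4$. Take $\theta$ and $T_0$ from Lemma \ref{nondeg}.
\item Choose integers $0=L_0<L_1<\cdots$ as follows. For every probability vector with all entries at least $\theta$, an i.i.d.\ word of length $L_h-L_{h-1}$ contains all the words $aa$, $a\in D$, with probability at least $1-\eta2^{-h}$.
\item Choose $\rho=e^{-n_1}$, with $n_1\in\N$, as follows. Whenever $x_1\cdots x_{L_1}$ contains every letter, $\pi(x)$ is at distance at least $\rho e^{\chi_+}$ from the boundary of $[0,1]^d$. This is possible by the Convention.
\end{itemize}

For each small $\eps>0$ we make the following choices in turn. Take $F\in\cL$ with $S(F)<s+\eps$. By Lemmas \ref{limit} and \ref{nondeg}, take $T\in[T_0,1/\chi_+]$ satisfying \eqref{deg}. Take $p$ from Lemma \ref{S}(a). Since $\eta<1/2$, all entries of $F(T)-F(T/2)$ are positive. Take a neighbourhood $V$ of $F$ on which they remain positive and on which $S(\cdot,p)<s+2\eps$. Take an $\eps$-example satisfying \eqref{L}. Finally take $N$ from a sequence along which $\nu\{F_{x,N}\in V\}$ is bounded below.

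Since $N$ is chosen last, we may assume that each of the finitely many constants below which depend on $p$ or on the example is at most $\eps N$. We write $o(\cdot)$ for limits as $\eps\to0$. Put
$$P=\nu(\,\cdot\mid F_{x,N}\in V),\quad p_i=p(i/N),\quad\mu=\mu_{p,N},\quad M=\lfloor\chi_-TN/3\rfloor,$$
and $W(Q)=\omega(\Int R(Q))$. Then $M\leq N$, and $N/M$ is bounded independently of $\eps$. By \eqref{mass} and \eqref{nu},
\begin{equation}\label{Pmu}
P(Q)\leq e^{4\eps N}\mu(Q)\qquad(Q\in\cQ_N).
\end{equation}
For $n\leq M$ we have $k_j(n,x)\leq TN/2$. For $P$-a.e.\ $x$, every letter occurs in $x$ at a position greater than $TN/2$. By the Convention, $\pi(x)\in\Int R(Q_n(x))$. Since $\pi P$ is bounded by a constant multiple of $\omega$,
\begin{equation}\label{PW}
P(Q)\leq e^{\eps N}W(Q)\qquad(Q\in\cQ_n,\ n\leq M).
\end{equation}

\subsection{Proof of Theorem \ref{thm1}: choice of a cube}

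Choose $n$ uniformly from $\{1,\dots,M\}$ and, independently, choose $x$ with law $P$. For $Q\in\cQ_n$ with $P(Q)>0$, and $h\geq1$, put
$$\mathcal E_h(Q)=\sum_{\substack{Q'\in\cQ_{n+h}\\Q'\subset Q}}\Big(\Big|\frac{P(Q')}{P(Q)}-\frac{\mu(Q')}{\mu(Q)}\Big|+\Big|\frac{P(Q')}{P(Q)}-\frac{W(Q')}{W(Q)}\Big|\Big).$$

\begin{lemma}\label{close}
For fixed $h$, the expectation of $\mathcal E_h(Q_n(x))$ is $o(1)$.
\end{lemma}

\begin{proof}
The boxes are nested and have disjoint interiors, so the numbers $W(Q')/W(Q)$ have sum at most $1$. We regard them as a probability vector by adding one extra atom. Put
$$\Gamma_n=\sum_{Q\in\cQ_n}P(Q)\log\frac{P(Q)}{W(Q)}.$$
By the chain rule, $\Gamma_{n+h}-\Gamma_n$ is the $P$-average over $Q\in\cQ_n$ of the relative entropy of $(P(Q')/P(Q))_{Q'}$ with respect to this vector. So $\Gamma_n$ is nondecreasing. Also $\Gamma_0\geq0$, and $\Gamma_M\leq\eps N$ by \eqref{PW}. Therefore
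$$\sum_{n\leq M-h}(\Gamma_{n+h}-\Gamma_n)\leq h\eps N=o(M).$$
Pinsker's inequality now bounds the terms of $\mathcal E_h$ which involve $W$. The terms involving $\mu$ are treated in the same way, using \eqref{Pmu}.
\end{proof}

For $j\neq l$ put $X_i^{jl}(x)=\sum_{i'\leq i}(\chi_j(x_{i'})-\chi_l(x_{i'}))$. A position $i$ is \emph{$h$-regular} for $x$ if the following hold.
\begin{enumerate}
\item[(R1)] $p_{i+1}=\dots=p_{i+L_h}$, and all entries of this vector are at least $\theta$.
\item[(R2)] For $1\leq g\leq h$, the word $x_{i+L_{g-1}+1}\cdots x_{i+L_g}$ contains every $aa$.
\item[(R3)] $|X_i^{jl}(x)|>h$ for all $j\neq l$.
\end{enumerate}

\begin{lemma}\label{regular}
Fix $h$. With probability at least $1-\kappa/4-o(1)$, all the positions $k_1(n,x),\dots,k_d(n,x)$ are $h$-regular for $x$.
\end{lemma}

\begin{proof}
Since $T\leq1/\chi_+$, the cube $Q_N(x)$ determines the first $\lfloor TN\rfloor$ letters of $x$. By \eqref{Pmu}, the relative entropy of $P$ with respect to $\mu$ on these letters is at most $4\eps N$. As $\mu$ is a product measure, relative entropy is superadditive over disjoint blocks of positions. So, for fixed $L$, Pinsker's inequality gives
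\begin{equation}\label{TV}
\sum_{0\leq i\leq TN-L}\|P_{i,L}-\mu_{i,L}\|_1=o(N),
\end{equation}
where $P_{i,L}$ and $\mu_{i,L}$ are the two laws of $x_{i+1}\cdots x_{i+L}$.

We count the positions $i\leq TN/2$ which are not $h$-regular. If $p(t)$ has an entry less than $\theta$, then $\min_aF_a'(t)\leq2\theta$ or $\|p(t)-F'(t)\|_1\geq\theta$. By \eqref{deg} and the choice of $p$, (R1) fails at no more than $\eta TN+o(N)$ positions. By \eqref{TV} and the choice of the $L_g$, the expected number of positions where (R1) holds and (R2) fails is at most $\eta TN+o(N)$.

For (R3), fix $j\neq l$ and divide the positions into blocks of length $L$. Apart from $o(N)$ exceptions, each position satisfying (R1) lies in a block on which $p_i$ is constant with entries at least $\theta$. Let $Y$ be the number of positions in such a block with $|X_i^{jl}|\leq h$. Then $Y^2\leq Y'$, where $Y'$ counts the pairs $(i,i')$ in the block with $|X_i^{jl}-X_{i'}^{jl}|\leq2h$. The variable $Y'$ depends only on the letters in the block.

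The function $\chi_j-\chi_l$ is not identically zero. So, under $\mu$, the increments of $X^{jl}$ in the block are either a nonzero constant, or are bounded and i.i.d.\ with variance bounded below in terms of $\theta$. In the second case apply the Berry--Esseen theorem. In both cases $L^{-2}\int Y'\,d\mu\to0$ as $L\to\infty$, uniformly in the block and in $\eps$. Use \eqref{TV} and the Cauchy--Schwarz inequality, and let first $\eps\to0$ and then $L\to\infty$. The expected number of positions where (R1) holds and (R3) fails is thus $o(N)$.

In total, the expected number of irregular positions $i\leq TN/2$ is at most $2\eta TN+o(N)$. Each map $n\mapsto k_j(n,x)$ is at most $(\chi_++1)$-to-one. Hence the probability that some $k_j(n,x)$ is irregular is at most
$$d(\chi_++1)\frac{2\eta TN}{M}+o(1)\leq\frac\kappa4+o(1).\qedhere$$
\end{proof}

Call $m\geq0$ a \emph{record} of $y\in E$ if $\Lambda_{m'}(y)-\Lambda_m(y)\geq\beta(m'-m)$ for all $m'\geq m$. The next lemma is a variant of Pliss' lemma.

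\begin{lemma}\label{record}
For small $\eps$, every $y\in E$ has at least $\kappa M$ records less than $M$.
\end{lemma}

\begin{proof}
Put $B_m=\Lambda_m(y)-\beta m$ and $B_m^*=\min_{m'\geq m}B_{m'}$. By \eqref{E},
$$B_M^*-B_0^*\geq(s-\eps-\beta)M-\Lambda_0(y)\geq(s-\beta)M/2.$$
If $B_{m+1}^*>B_m^*$, then $B_m^*=B_m$. In that case $m$ is a record, and $B_{m+1}^*-B_m^*\leq\Lambda_{m+1}(y)-\Lambda_m(y)$. So if there are $r$ records less than $M$, then \eqref{E} and the Cauchy--Schwarz inequality give $(s-\beta)M/2\leq\sqrt{rC_dM}$.
\end{proof}

Call the pair $(n,x)$ \emph{$h$-good} if $\pi(x)\in E$, all the $k_j(n,x)$ are $h$-regular for $x$, the integer $n+n_1$ is a record of $\pi(x)$, and $R(Q_n(x))$ does not contain the pole. The last condition excludes only a number of values of $n$ that is bounded in terms of the example.

Fix $h$. By Lemmas \ref{regular} and \ref{record}, for small $\eps$ the pair is $h$-good with probability at least $\kappa/2$. So, with probability at least $\kappa/4$, the conditional probability of being $h$-good, given $n$ and $Q_n(x)$, is at least $\kappa/4$. By Lemma \ref{close}, we can therefore choose $\eps$, $n$ and $Q\in\cQ_n$ such that
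\begin{equation}\label{choice}
\mathcal E_h(Q)\leq1/h,\qquad P\big(\{x:(n,x)\text{ is }h\text{-good}\}\mid Q\big)\geq\kappa/4.
\end{equation}

\subsection{Proof of Theorem \ref{thm1}: passing to the limit}

Make the choice \eqref{choice} for each $h\geq1$. From now on $\omega,G,P,\mu,n$ and $Q$ depend on $h$, as do the numbers $k_j=k_j(n,x)$, $x\in Q$. Constants $C$ do not.

Let $\Phi_h$ be the homothety of ratio $e^n$ which maps $R(Q)$ onto a box $\prod_j[0,\ell_j^h]$. Put
$$\lambda^h=\frac{\Phi_h(\omega|_{\Int R(Q)})}{W(Q)},\qquad u_h=\frac{G\circ\Phi_h^{-1}}{e^{n(d-2)}W(Q)},$$
$$Z_h=\{\Phi_h(\pi(x)):x\in Q,\ (n,x)\text{ is }h\text{-good}\}.$$
In the open box, $u_h\geq0$ is subharmonic and $\Delta u_h=\lambda^h$.

Let $z\in Z_h$. By (R2) and the choice of $\rho$, the ball $B(z,\rho)$ lies in the open box, where $\lambda^h$ has total mass $1$. Since $n+n_1$ is a record, and $G=0$ on $E$,
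\begin{equation}\label{Frost}
u_h(z)=0,\qquad\lambda^h(B(z,r))\leq Cr^\beta\quad(0<r\leq\rho).
\end{equation}

By (R3), $h<|X_{k_j}^{jl}|\leq(|k_j-k_l|+1)\chi_+$. So $|k_j-k_l|\to\infty$ as $h\to\infty$, for all $j\neq l$. Fix $x^h\in Q$ with $(n,x^h)$ $h$-good. Pass to a subsequence along which:
\begin{itemize}
\item the order defined by $l\prec j\iff k_l>k_j$ is constant (it is admissible);
\item $\ell_j^h\to\ell_j>0$, $p_{k_j+1}\to q^j$ and $\sigma^{k_j}x^h\to y^j\in\Sigma$, for each $j$;
\item the closures of the $Z_h$ converge to a compact set $Z$ in the Hausdorff metric.
\end{itemize}
By (R1), all entries of $q^j$ are at least $\theta$. By (R2), every word $aa$ occurs infinitely often in every $y^j$.

Let $\lambda_j$ be the Moran measure with scale $\ell_j$, families $A_i=A_j(y_i^j)$, and the following weights: $w_i$ is the law of $b_j$ when $b$ has law $q^j$ conditioned on $b_l=y_{i,l}^j$ for all $l\prec j$. The pair $(A_i,w_i)$ depends only on the letter $y_i^j$. So $\lambda_j$ is a point mass if $j$ is trivial, and is repetitive otherwise. Put $\lambda=\lambda_1\times\dots\times\lambda_d$.

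Under $\mu(\cdot\mid Q)$ the letters are independent. Fix $L$. For large $h$, the $d$ windows of positions $k_j+1,\dots,k_j+L$ are disjoint. In the $j$th window, $Q$ prescribes exactly the coordinates $l\prec j$. The $j$th components of the letters in this window determine the $j$th coordinate of $\Phi_h\circ\pi$ up to an error $e^{-\chi_-L}$. It follows that the image of $\mu(\cdot\mid Q)$ under $\Phi_h\circ\pi$ converges weakly to $\lambda$.

After rescaling, the boxes of level $n+h$ have diameter at most $\sqrt d\,e^{-h}$. By the first part of \eqref{choice}, both $\lambda^h$ and the image of $P(\cdot\mid Q)$ also converge weakly to $\lambda$. The second part of \eqref{choice} and \eqref{Frost} then give
\begin{equation}\label{Z}
\lambda(Z)\geq\kappa/4,\qquad\lambda(B(z,r))\leq Cr^\beta\quad(z\in Z,\ 0<r\leq\rho/2).
\end{equation}

Since $\beta>d-2$, (P2) and \eqref{Frost} show that the mean of $u_h$ over $B(z,r)$ is at most $Cr^{\beta-d+2}$ for $z\in Z_h$ and $r<\rho$. Choose $z_0$ in the support of $\lambda|_Z$. By (P2), the $u_h$ are uniformly bounded on $B=B(z_0,\rho/4)$ for large $h$. By (P3), a subsequence converges in $L^1_{\rm loc}(B)$ to a bounded subharmonic function $u\geq0$, and $\Delta u=\lambda$ in $B$. The bound on the means passes to the limit at each point of $Z\cap B$. Hence $u=0$ on $Z\cap B$, a set of positive $\lambda$-measure.

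Let $e$ be the number of trivial coordinates. Then $\lambda$ lives on an affine subspace of dimension $d-e$. By \eqref{Z} and the mass distribution principle, $d-e\geq\beta>d-2$. So $e\leq1$, and Proposition \ref{rigid} applies. It shows that $e=1$, and that $\lambda_j$ is not singular when $j$ is not trivial.

If a coordinate $j$ is not full, then a fibre of total length less than $1$ occurs infinitely often among the $A_i$, and the support of $\lambda_j$ has length zero. So all the $d-1$ nontrivial coordinates are full. The projections of the boxes $a([0,1]^d)$ along the trivial coordinate therefore cover $[0,1]^{d-1}$. Hence $K$ projects onto $[0,1]^{d-1}$, and $s\geq d-1$. On the other hand $\beta\leq d-e=d-1$, so $s\leq d-1$ by the choice of $\beta$. Thus $K$ is flat. \qed

\section{Main Result-Part 2}\label{main2}

We now treat the two cases excluded from Theorem \ref{thm1}.

\begin{theorem}\label{thm2}
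Let $K\subset\R^d$ be a nonpolar sponge, and let $\omega$ be the harmonic measure of the unbounded component $\Omega$ of $\R^d\setminus K$. Then $\dim\omega=\dim K$ if and only if
\begin{enumerate}
\item[(a)] $d\geq3$ and $\dim K=d-2$, or
\item[(b)] $K$ is flat.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $K$ is not polar, $\#D\geq2$. Lemma \ref{S}(b), applied to $F(t)=t\bar q$, gives $s>0$. Also $s\geq d-2$ by (P4). So if (a) and (b) both fail, Theorem \ref{thm1} applies and $\dim\omega<s$.

In case (a), $\omega$ is nonzero and does not charge polar sets. By (P4), $\dim\omega\geq d-2=s$.

Suppose now that $K$ is flat, with trivial coordinate $j$. Let $\Pi$ be the projection which forgets this coordinate. The boxes $\Pi a([0,1]^d)$, $a\in D$, tile $[0,1]^{d-1}$. Let $p(a)$ be their volumes. Then $\Pi\circ\pi$ maps $p^{\N}$ to Lebesgue measure.

\smallskip
\emph{Step 1.} We find a set $J$ of coordinates, $j\notin J$, such that $a_j$ is a function of $(a_l)_{l\in J}$ and
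\begin{equation}\label{dom}
\chi_l(p)<\chi_j(p)\qquad(l\in J).
\end{equation}
In case (LG), take $J=\{1,\dots,j-1\}$.

In case (B), each fibre of a coordinate $l\neq j$ consists of all the maps which occur in that coordinate. So $a\mapsto(a_l)_{l\neq j}$ identifies $D$ with a product set, and $p$ with a product measure. Let $J$ be the set of variables on which $a_j$ really depends.

Fix $l\in J$. For a probability vector $q$, let $c(q)$ be the conditional entropy of $a_j$ given all coordinates other than $j$ and $l$. The function $c$ is continuous and $c(p)>0$. If $j\notin I$, then
$$H_I(q)\geq\sum_{i\in I}\chi_i(q)-\KL(q\|p).$$
Apply Lemma \ref{S}(b) to $F(t)=tq$. If $\chi_l(q)>\chi_j(q)$, we get
$$s\geq d-1-\frac{\KL(q\|p)}{\chi_-}+c(q)\Big(\frac1{\chi_j(q)}-\frac1{\chi_l(q)}\Big).$$
Suppose that $\chi_l(p)\geq\chi_j(p)$. Since $\chi_l\neq\chi_j$, some letter $a$ has $\chi_l(a)>\chi_j(a)$. Take $q=(1-\eps)p+\eps\delta_a$. Then $\KL(q\|p)=O(\eps^2)$, while the last term is at least a positive multiple of $\eps$. So $s>d-1$, contrary to flatness. This proves \eqref{dom}.

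\smallskip
\emph{Step 2.} We show that for $p^{\N}$-a.e.\ $x$ there is $L<\infty$ such that $z=\pi(x)$ satisfies
\begin{equation}\label{cone}
|y_j-z_j|\leq L\,|\Pi y-\Pi z|\qquad\text{for all }y\in K.
\end{equation}
If $J=\emptyset$, then $y_j$ is constant on $K$ and there is nothing to prove.

Otherwise put $I_{k,l}=x_{1,l}\circ\dots\circ x_{k,l}([0,1])$ and $r_k=\min_{l\in J}\operatorname{dist}(z_l,\partial I_{k,l})$. For $l\in J$, the $l$th coordinate of $\pi(\sigma^kx)$ is uniformly distributed. By the Borel--Cantelli lemma, almost surely $r_k\geq k^{-2}\min_{l\in J}|I_{k,l}|$ for all large $k$. The strong law and \eqref{dom} then give $|I_{k,j}|/r_{k+1}\to0$.

Let $y=\pi(x')$ satisfy $r_{k+1}\leq|y-z|<r_k$. In the coordinates $J$, different words of length $k$ give boxes with disjoint interiors. So $x_{i,l}'=x_{i,l}$ for $i\leq k$ and $l\in J$, and hence also for $l=j$. Thus $|y_j-z_j|\leq|I_{k,j}|$. This shows that $|y_j-z_j|=o(|y-z|)$ as $y\to z$ in $K$, which gives \eqref{cone} near $z$.

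The same argument shows that $\Pi y=\Pi z$ forces $y=z$. By compactness, $|\Pi y-\Pi z|$ is bounded below on the rest of $K$. This proves \eqref{cone}.

\smallskip
\emph{Step 3.} For some $L$, the compact set $Y$ of points $z\in K$ satisfying \eqref{cone} has $|\Pi Y|>0$, and so $\mathcal H^{d-1}(Y)>0$. The function
$$g(\xi)=\min_{z\in Y}\big(z_j+L|\xi-\Pi z|\big)$$
is Lipschitz, and its graph contains $Y$. The region above the graph is connected, unbounded and disjoint from $K$, so it lies in $\Omega$. Intersect this region with a large box. We obtain a bounded Lipschitz domain $\Omega'\subset\Omega$ with $Y\subset\partial\Omega'\cap\partial\Omega$.

Place the pole in $\Omega'$. By the maximum principle, the harmonic measure of $\Omega'$ is at most $\omega$ on subsets of $Y$. By Theorem \ref{Dahlberg}, every Borel set carrying $\omega$ contains $\mathcal H^{d-1}$-almost all of $Y$. Hence $\dim\omega\geq d-1=s$.
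\end{proof}

\section{Examples for Theorem \ref{thm1} and Theorem \ref{thm2}}\label{ex}

\begin{example}\label{BM}
Let $K$ be a Bedford--McMullen carpet on an $m\times n$ grid, $m<n$, with at least two rectangles. It satisfies (LG). It has positive dimension, so it is not polar in the plane. By \eqref{McM}, it is flat exactly when every column contains one rectangle, or when the rectangles form a single complete column. For all other patterns $\dim\omega<\dim K$. When $\dim K\leq1$, this does not follow from the theorem of Jones and Wolff.
\end{example}

\begin{example}
Keep all boxes of an $m_1\times\dots\times m_d$ grid with $2\leq m_1<\dots<m_d$. Then $K=[0,1]^d$, which is not flat. Applying Theorem \ref{thm1} to its integer translates gives $\dim\omega\leq d-\delta$ for every domain. This is the theorem of Bourgain \cite{Bo}.
\end{example}

\begin{example}
Case (a) of Theorem \ref{thm2} occurs for every $d\geq3$. Let $K_0$ be the carpet on the $3\times9$ grid with rectangles
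$$(0,0),\ (2,0),\ (2,2),\ (2,4),\ (2,6).$$
The closed rectangles are disjoint, so $K_0$ is a Cantor repeller of a piecewise affine expanding map. Its nonzero column counts are $1$ and $4$. By \eqref{McM},
$$\dim K_0=\log_3(1^{1/2}+4^{1/2})=1.$$
By Example \ref{BM}, its harmonic measure in the plane has dimension less than $1$.

For $d\geq3$ let $K=K_0\times[0,1]^{d-3}\times\{0\}$. This is a sponge on the grid with bases $3<9<10<\dots<d+7$, and $\dim K=d-2$. By Theorem \ref{Peres} and Frostman's lemma, after taking a product with Lebesgue measure, $K$ carries a probability measure $\zeta$ with
$$\zeta(B(y,r))\leq Cr^{d-2}\exp\Big(-\frac{c|\log r|}{(\log|\log r|)^2}\Big)$$
for all $y$ and all small $r$. Hence $\int_0^1\zeta(B(y,r))r^{1-d}\,dr$ is bounded in $y$, and so is the Newtonian potential of $\zeta$. By (P4), $K$ is not polar. Theorem \ref{thm2} gives $\dim\omega=\dim K$.

In particular, the Cantor set $K_0$ has dimension drop as a subset of $\R^2$ and has none as a subset of $\R^3$.
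\end{example}

\section{Problems}\label{pr}

Our argument uses the exact translations between the pieces $fg$ and $gf$ of a magnified sponge, together with compactness. The following questions lie beyond it.

\medskip
\emph{Question 1.} Does dimension drop hold for every strongly separated planar self-affine set with strongly irreducible linear parts? The magnified pieces then depend on a direction which varies from place to place, and need not be translates of one another.

\medskip
\emph{Question 2.} Does Theorem \ref{thm1} hold for diagonal systems whose coordinate projections overlap, with a suitable notion of flatness?

\medskip
\emph{Question 3.} Can $\delta$ be bounded below explicitly in terms of the contractions? Is the supremum of $\dim(\omega|_K)$ over all domains attained?

\end{document}
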